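\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.0in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Claim}[theorem]{Claim}
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\hD}{\widehat D}
\newcommand{\hC}{\widehat{\mathbb C}}
\newcommand{\bm}{\mathbf m}
\newcommand{\be}{\mathbf e}
\newcommand{\dd}{\mathsf d}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\title{Spectral gaps and Fourier decay for rational maps\\ and the Mandelbrot set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $f$ be any rational map of degree at least two. We prove that its measure of maximal entropy has polynomial Fourier decay unless the Julia set lies on a line. If $f$ is not exceptional, the same holds for the equilibrium state of every hyperbolic H\"older potential. We deduce polynomial decay for the harmonic measure of the Mandelbrot set away from its tip, and for the whole harmonic measure of its analogues of higher degree. The proof carries the method of Algom, Rodriguez Hertz and Wang (2024) to a setting with no uniform hyperbolicity and no condition on the critical orbits.
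\end{abstract}

\section{Introduction}
\subsection{Fourier decay for rational maps}
For a finite Borel measure $\mu$ on $\C=\R^2$ write
$$\widehat\mu(\xi)=\int e^{2\pi i\langle \xi,z\rangle}\,d\mu(z).$$
The measure is \emph{Rajchman} if $\widehat\mu$ vanishes at infinity. It has \emph{polynomial Fourier decay} if $\widehat\mu(\xi)=O(|\xi|^{-\kappa})$ for some $\kappa>0$. A set has positive Fourier dimension when it carries a probability measure with polynomial decay. Such bounds have consequences for normal numbers \cite{DEL}, sets of uniqueness and fractal uncertainty principles \cite{BD}; see the survey \cite{Sa}. Non-linear dynamics is expected to produce decay. We confirm this for the measure of maximal entropy of every rational map.

Let $f:\hC\to\hC$ be a rational map of degree $d\ge2$ with Julia set $J$. It has a unique measure of maximal entropy \cite{Ly,FLM}. For a polynomial, this is the harmonic measure of $J$ seen from infinity \cite{Br}. More generally, let $\varphi:J\to\R$ be H\"older continuous, with pressure $\mathcal P(\varphi)$ and Birkhoff sums $S_n\varphi$. The potential $\varphi$ is \emph{hyperbolic} if $\sup_J S_n\varphi<n\mathcal P(\varphi)$ for some $n\ge 1$. It then has a unique equilibrium state $\mu_\varphi$ \cite{DU,Pr}, and $\varphi=0$ gives the measure of maximal entropy. These measures have no atoms, so we regard them as measures on $\C$. The map $f$ is \emph{exceptional} if it is M\"obius conjugate to $z^{\pm d}$, to plus or minus a Chebyshev polynomial, or to a Latt\`es map.

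\begin{theorem}\label{main}
Let $f$ be a rational map of degree at least two. Assume that either
\begin{enumerate}
\item $\mu$ is the measure of maximal entropy of $f$; or
\item $f$ is not exceptional, and $\mu$ is the equilibrium state of a hyperbolic H\"older potential.
\end{enumerate}
If $J\cap\C$ is not contained in a line, then there are $C,\kappa>0$ such that
$$|\widehat\mu(\xi)|\le C|\xi|^{-\kappa}\qquad\text{for all }\xi\neq0.$$
If $J\cap \C$ is contained in a line, the same bound holds for $\xi$ parallel to that line.
\end{theorem}

The estimates behind Theorem \ref{main} are stable under perturbation of the map, and this lets us pass to parameter space. Put $f_c(z)=z^d+c$. Let $\cM_d$ be the set of $c$ for which the Julia set of $f_c$ is connected, so that $\cM_2$ is the Mandelbrot set. Let $\bm_d$ be the harmonic measure of $\partial\cM_d$ seen from infinity.

\begin{theorem}\label{mandel}
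For $d\ge3$ the measure $\bm_d$ has polynomial Fourier decay. For $d=2$ the measure $\psi\,\bm_2$ has polynomial Fourier decay for every smooth $\psi$ that vanishes near $-2$. In particular, $\bm_2$ is Rajchman and the boundary of the Mandelbrot set has positive Fourier dimension.
\end{theorem}

Some comments on the hypotheses are in order.
\begin{enumerate}
\item A measure on a line has no decay in the normal direction. So Theorem \ref{main} determines exactly which measures of maximal entropy have polynomial decay.
\item The Julia set may contain critical points and indifferent cycles, and it need not be locally connected. The theorem applies to $z^2+\frac14$, to $z^2+i$, to the Feigenbaum polynomial, to Siegel and Cremer polynomials, and to maps with a critical orbit dense in the sphere.
\item A H\"older potential of oscillation less than $\log d$ is always hyperbolic. For topological Collet--Eckmann maps every H\"older potential is hyperbolic \cite{IR}. We do not treat non-constant potentials for exceptional maps.
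\item The parameter $-2$ is special because $z^2-2$ is a Chebyshev polynomial, whose Julia set is a segment. Our constants degenerate there, and we obtain no rate for $\bm_2$ without the cutoff.
\end{enumerate}
By the criterion of \cite{DEL}, it follows for example that the real and imaginary parts of $\bm_d$-almost every parameter are normal in every base, for every $d\ge2$.

The closest earlier result is due to Leclerc \cite{Le}. He proved polynomial decay for equilibrium states of \emph{hyperbolic} rational maps whose Julia set is not contained in a circle. His proof combines the sum-product approach of Bourgain--Dyatlov \cite{BD} and Li--Naud--Pan \cite{LNP} with the transfer operator bounds of Oh--Winter \cite{OW}. Algom, Rodriguez Hertz and Wang \cite{ARW2} proved polynomial decay for self-conformal measures of finite, non-linear, holomorphic iterated function systems (IFSs) in the plane, with arbitrary overlaps. This followed their work \cite{ARW1} and that of Baker--Sahlsten \cite{BS} on the line. Further results in higher dimension are due to Baker--Khalil--Sahlsten \cite{BKS} and, for non-linear images of self-similar measures, to Banaji--Yu \cite{BY}. On the line there are also results for infinitely many branches \cite{JS,BB} and for parabolic maps \cite{LPS}.

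For a non-hyperbolic rational map, theorems on finite IFSs apply only to uniformly expanding subsets of $J$, and these are null for the measures of Theorem \ref{main}. We know of no earlier proof even of the Rajchman property for general rational maps, and of no earlier decay estimate for $\bm_d$.

\subsection{A spectral gap without uniform hyperbolicity}
We follow the plan of \cite{ARW2}. One first proves a spectral gap for the transfer operator twisted by the norm and the angle of the derivative. This controls the distribution of the derivative cocycle at exponentially small scales. Linearization then bounds a single Fourier coefficient by an average of Fourier coefficients, which is small. The spectral gap comes from Dolgopyat's method \cite{Dol}, in the form developed by Naud \cite{Na} and Oh--Winter \cite{OW}. The key idea of \cite{ARW1,ARW2} is that this method does not need the measure to be doubling. It suffices that small subsystems supply uniform non-integrability (UNI) and the non-concentration property (NCP), and one may condition on the remaining randomness.

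To use this idea we represent $\mu$ by a countable IFS of inverse branches with exponential tails (Theorem \ref{induce}). Inducing schemes with exponential tails for these measures were constructed by Szostakiewicz, Urba\'nski and Zdunik \cite{SUZ}. We give a short construction because we need a round disc, Koebe space, and constants that are uniform in the map. It uses the counting of inverse branches from \cite{Ly,FLM} and the nice sets of Rivera-Letelier \cite{RL} and Dobbs \cite{Dob}.

The random model of \cite{ARW2} relies on contraction ratios bounded away from zero, so that every point lies in a cylinder of every size. This fails for a countable IFS, where one letter can jump over the scale at which cancellation takes place. We therefore condition along stopping times instead of fixing a model in advance. We show that jumps are rare, and that at every other stopping time a word from a fixed finite list leads to cancellation. Large deviations were used for a related purpose, in the presence of cusps, by Li--Pan--Sarkar \cite{LiPS}. We need only an upper bound for the law of the derivative cocycle, so no renewal theorem is required.

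For Theorem \ref{mandel} we show that, outside a set of polynomially small measure, $\bm_d$ is close at small scales to conformal copies of measures of maximal entropy. Similarity between the parameter and dynamical planes goes back to Tan Lei \cite{Tan}. The version needed here follows from the H\"older continuity of the Green function.

\section{Spectral gap}
\subsection{Notation and conventions}
We write $B_r(z)$ for an open disc, $B_r=B_r(0)$, $D=\overline{B_1}$ and $\hD=B_2$. Circles in $\hC$ include lines. The sphere carries the metric $|dz|/(1+|z|^2)$, of total area $\pi$, and $g^\#=|g'|/(1+|g|^2)$. The push-forward of a measure $\nu$ by $g$ is $g(\nu)$. The norm $\|\cdot\|$ is the supremum norm, and $\|\cdot\|_\alpha$ is the supremum norm plus the $\alpha$-H\"older constant. The letters $C$ and $\kappa$ denote large and small positive constants that may change from line to line. Numbered constants are fixed.

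For univalent $g$ put $\cN g=g''/g'$, so that $\cN(g\circ h)=(\cN g\circ h)h'+\cN h$. If $g:\hD\to D$ is univalent and $|g'|\le\frac12$, then
$$\cN_\infty g:=\lim_{j\to\infty}\cN(g^j)=\sum_{j\ge0}(\cN g\circ g^j)\,(g^j)'$$
is holomorphic on $\hD$. A holomorphic map is \emph{real} if it takes real values on the real axis.

\subsection{Preliminaries}
\begin{Definition}\label{system}
Let $\K\in\{\R,\C\}$, $L\ge2$ and $0<\alpha\le1$. An \emph{$(L,\alpha)$-system over $\K$} consists of a countable alphabet $\A$, a compact set $X\subset D\cap\K$, maps $g_a$, functions $p_a:X\to(0,1]$ and integers $n_a\ge1$ for $a\in\A$, and a probability measure $\nu$ on $X$, such that:
\begin{enumerate}
\item[(S1)] Each $g_a:\hD\to D$ is univalent, $|g_a'|\le\frac12$ and $g_a(X)\subset X$. If $\K=\R$, then $g_a$ is real.
\item[(S2)] $\sum_ap_a=1$, $\ |\log p_a(x)-\log p_a(y)|\le L|x-y|^\alpha$, and $\nu=\sum_ag_a(p_a\nu)$.
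\item[(S3)] $|g_a'|\ge e^{-Ln_a}$ on $D$, $\ p_a\ge e^{-Ln_a}$, and $\sum_a\|p_a\|e^{2n_a/L}\le L$.
\item[(S4)] There are letters $a_1,a_2$ with $n_{a_1},n_{a_2}\le L$ and $\int|\cN_\infty g_{a_1}-\cN_\infty g_{a_2}|\,d\nu\ge1/L$.
\item[(S5)] For every univalent $G:\hD\to\C$ with $|G'(0)|=1$, assumed real if $\K=\R$,
$$\iint|\re(G(x)-G(y))|\,d\nu(x)d\nu(y)\ge1/L.$$
\end{enumerate}
\end{Definition}
No separation is assumed. \emph{In every statement about an $(L,\alpha)$-system, the constants depend only on $L$ and $\alpha$.}

Fix such a system. For a word $w=w_1\cdots w_n$ put
$$g_w=g_{w_1}\circ\dots\circ g_{w_n},\qquad n_w=\sum_i n_{w_i},\qquad s(w)=\max_D|g_w'|,$$
and define $p_w$ by the rule $p_{uv}=(p_u\circ g_v)p_v$. For the empty word $g_w$ is the identity and $p_w=1$. By Koebe's distortion theorem there is an absolute constant $K\ge1$ such that, for all $w$ and all $x,y\in D$,
\begin{equation}\label{koebe}
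|g_w'(x)|\ge \frac{s(w)}K,\qquad |g_w(x)-g_w(y)|\ge\frac{s(w)}K|x-y|,\qquad |\cN g_w(x)|,\ |(\cN g_w)'(x)|\le K.
\end{equation}
In particular $s(u)s(v)/K\le s(uv)\le s(u)s(v)$. Summing (S2) along a word gives
\begin{equation}\label{holder}
|\log p_w(x)-\log p_w(y)|\le C|x-y|^\alpha,\qquad\text{hence}\qquad \|p_w\|\le C\min_Xp_w .
\end{equation}
For $x\in X$ let $\mathbb P^n_x$ be the probability on $\A^n$ that gives $w$ the mass $p_w(x)$.

\begin{Lemma}\label{basic}
\begin{enumerate}
\item Let $|u|+|v|\le n$. Under $\mathbb P_x^n$, given that the word begins with $u$, the probability that it begins with $uv$ lies between $C^{-1}\|p_v\|$ and $C\|p_v\|$.
\item For $r>0$, the sum of $\|p_w\|$ over $w\in\A^n$ with $s(w)\le r$ is at most $L^nr^{1/L^2}$.
\item For $k\ge1$ and $\eta>0$, the union of the sets $g_v(X)$ with $v\in\A^k$ and $n_v\le kL^2/\eta$ has $\nu$-measure at least $1-\eta$.
\end{enumerate}
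\end{Lemma}
\begin{proof}
By \eqref{holder}, the two events in (1) have probabilities comparable to $\|p_u\|$ and $\|p_u\|\|p_v\|$. For (2), use $s(w)^{-1/L^2}\le e^{n_w/L}$ and $\sum_{w\in\A^n}\|p_w\|e^{n_w/L}\le L^n$. For (3), note that $\nu=\sum_{v\in\A^k}g_v(p_v\nu)$ and $\sum_{v}n_vp_v\le k\sum_an_a\|p_a\|\le kL^2$, and apply Markov's inequality.
\end{proof}

The next two claims are the forms of UNI and NCP that we use. As in \cite{ARW2}, we append a fixed word to make UNI hold on the whole disc.

\begin{Claim}\label{uni}
There are $\delta_1>0$ and $N_0$ such that for every $N\ge N_0$ there are $u_1,u_2\in\A^N$ with $p_{u_1},p_{u_2}\ge e^{-CN}$ and $|\cN g_{u_1}-\cN g_{u_2}|\ge\delta_1$ on $D$.
\end{Claim}
\begin{proof}
On $D$, the function $\Gamma=\cN_\infty g_{a_1}-\cN_\infty g_{a_2}$ is bounded by $2K$ and is $2K$-Lipschitz. By (S4), the set $\{|\Gamma|\ge1/(2L)\}$ has $\nu$-measure at least $1/(4KL)$. Take $j$ with $4K2^{-j}\le1/(4L)$. By Lemma \ref{basic}(3), this set meets $g_v(X)$ for some $v\in\A^j$ with $n_v\le C$. Hence $|\Gamma|\ge1/(4L)$ on $g_v(D)$. Put $u_i=a_i^{N-j}v$. Since $|\cN(g_a^m)-\cN_\infty g_a|\le 2K2^{-m}$ on $D$, for large $N$ we get
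$$|\cN g_{u_1}-\cN g_{u_2}|=|g_v'|\cdot\big|\cN(g_{a_1}^{N-j})-\cN(g_{a_2}^{N-j})\big|\circ g_v\ge\frac{e^{-Ln_v}}{8L}.$$
The bound on $p_{u_i}$ follows from (S3).
\end{proof}

\begin{Claim}\label{ncp}
There are $\delta_2>0$, $k\ge1$ and $C_0$ with the following property. Call $v\in\A^k$ a \emph{test word} if $n_v\le C_0$. For every word $w$ and every $\be\in\K$ with $|\be|=1$ there are test words $v,v'$ such that
$$|\re(\be(x-y))|\ge\delta_2\,s(w)\qquad\text{for all }x\in g_{wv}(D),\ y\in g_{wv'}(D).$$
\end{Claim}
\begin{proof}
The map $G=\be\, g_w/|g_w'(0)|$ is $K$-Lipschitz on $D$. By (S5), the pairs $(x,y)$ with $|\re(G(x)-G(y))|\ge1/(2L)$ have $\nu\times\nu$-measure at least $1/(4KL)$. Take $k$ with $4K2^{-k}\le1/(4L)$, and apply Lemma \ref{basic}(3) with $\eta=1/(16KL)$. We find such a pair in $g_v(X)\times g_{v'}(X)$ with $n_v,n_{v'}\le C_0:=kL^2/\eta$. Then $|\re(G(x)-G(y))|\ge1/(4L)$ on $g_v(D)\times g_{v'}(D)$, and $\delta_2=1/(4KL)$ works.
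\end{proof}

We keep this value of $k$ throughout. By Lemma \ref{basic}(1) and (S3) there is $p_0>0$ such that
\begin{equation}\label{test}
\text{after any prefix, each test word comes next with conditional probability at least }p_0,
\end{equation}
provided at least $k$ letters remain. A first consequence is a Frostman bound, by a standard argument (compare \cite{FL}).

\begin{Lemma}\label{frostman}
We have $\nu(B_r(z))\le Cr^{\kappa}$ for all $z\in\C$ and $r>0$.
\end{Lemma}
\begin{proof}
If $s(w)>2r/\delta_2$, then by Claim \ref{ncp} some test word $v$ has $g_{wv}(D)\cap B_r(z)=\emptyset$. Apply this to the prefixes of length $0,k,\dots,(j-1)k$ of a word $w\in\A^{jk}$. By \eqref{test} and Lemma \ref{basic}(2),
$$\nu(B_r(z))=\int\mathbb P_x^{jk}\big(g_w(x)\in B_r(z)\big)\,d\nu(x)\le(1-p_0)^j+L^{jk}(2r/\delta_2)^{1/L^2}.$$
For $r<1$, take $j$ to be the integer part of a small multiple of $\log(1/r)$.
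\end{proof}

\subsection{An inducing construction}
Given a rational map, put $S=\hC$ and $\K=\C$ if $J$ lies in no circle. Otherwise let $S$ be the circle containing $J$, and put $\K=\R$.

\begin{theorem}\label{induce}
Let $f$ be non-exceptional, and let $\mu$ be the equilibrium state of a hyperbolic $\alpha$-H\"older potential. After a M\"obius conjugation, which sends $S$ to $\R\cup\{\infty\}$ if $\K=\R$, there are $L$ and an $(L,\alpha)$-system over $\K$ such that:
\begin{enumerate}
\item $f^{n_a}\circ g_a$ is the identity for every $a\in\A$.
\item The maps $g_{a,j}=f^j\circ g_a$, $0\le j<n_a$, send $\hD\cap\K$ into $S$, and $e^{-Ln_a}\le g_{a,j}^\#\le L$ on $\hD$.
\item For some $Z\ge1$,
$$\mu=\frac1Z\sum_{a\in\A}\sum_{j=0}^{n_a-1}g_{a,j}(p_a\nu).$$
\end{enumerate}
Moreover, suppose that the Julia set of $f_{c_0}$ lies in no circle. Then the conclusion holds for the measure of maximal entropy of $f_c$ for all $c$ near $c_0$, with $\K=\C$, $\alpha=1$, and with $L$ and an affine conjugation that do not depend on $c$.
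\end{theorem}

We use the following published results.
\begin{enumerate}
\item[(F1)] \cite{DU,Pr} Let $\varphi$ be H\"older with $\sup\varphi<\mathcal P(\varphi)=0$. Let $\mathcal L\psi(x)=\sum_{f(y)=x}e^{\varphi(y)}\psi(y)$, counting multiplicities. There are a probability measure $\tilde\mu$ on $J$ and a continuous $\varrho>0$ with $\mathcal L^*\tilde\mu=\tilde\mu$, $\mathcal L\varrho=\varrho$ and $\mu_\varphi=\varrho\tilde\mu$. The measure $\mu_\varphi$ is ergodic, has no atoms, and has support $J$. If $\varphi=-\log d$, then $\varrho=1$.
\item[(F2)] \cite{EvS}, see also \cite{BE}. If a non-empty relatively open subset of $J$ lies in a smooth curve, then $J$ lies in a circle.
\item[(F3)] \cite{Ri}, see also \cite{Mi}. Suppose a non-constant periodic meromorphic function $\Psi$ on $\C$ satisfies $\Psi(\lambda z)=f^n(\Psi(z))$ for some $n\ge1$ and $|\lambda|>1$. Then $f^n$, and hence $f$, is exceptional.
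\item[(F4)] (Dufresnoy's inequality \cite[Chapter 6]{Ha}.) If $g:B_\epsilon(x)\to\hC$ is univalent and its image has spherical area $A<\pi$, then $\epsilon^2g^\#(x)^2\le A/(\pi-A)$.
\end{enumerate}

Replacing $\varphi$ by $S_n\varphi/n-\mathcal P(\varphi)$ does not change $\mu$. So we assume $\mathcal P(\varphi)=0$ and $\sup\varphi=-4\gamma<0$. Consider the \emph{backward chain}: the Markov chain on $J$ that moves from $x$ to $y\in f^{-1}(x)$ with probability $e^{\varphi(y)}\varrho(y)/\varrho(x)$. We start it outside the countable set of critical values of the iterates of $f$, so no multiplicities occur. By (F1), if $x$ has law $\mu$, then $(f^nx,f^{n-1}x,\dots,x)$ is a path of this chain with initial law $\mu$. From a given point, each path of length $n$ has probability between $C^{-n}$ and $C_\varrho e^{-4\gamma n}$, where $C_\varrho=\max\varrho/\min\varrho$.

\subsubsection{Good branches}
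Choose a point of $J$ that is neither periodic nor a critical value of an iterate. Conjugate so that this point is $0$, and so that $S=\R\cup\{\infty\}$ if $\K=\R$. Choose $n_0$ with
$$2dC_\varrho\sum_{n\ge n_0}e^{-4\gamma n}\le\tfrac14,$$
and then $R_0<\frac1{10}$ such that $\overline{B_{3R_0}}$ contains no critical value of $f^{n_0}$. Put $\epsilon_n=R_0/(16dn^3)$. The map $f^n$ has at most $2dn$ critical values, and $\sum_n4dn\epsilon_n<R_0$. So there is $R\in[R_0,2R_0]$ such that, for every $n$, the annulus $\{R-\epsilon_n<|z|<R+\epsilon_n\}$ contains no critical value of $f^n$.

A \emph{branch of order $n\ge0$} on a disc is a holomorphic map $g$ from the disc to $\hC$ with $f^n\circ g=\mathrm{id}$. Its \emph{tails} are the branches $f^j\circ g$, $0\le j\le n$. The image of $g$ is a connected component of the $f^n$-preimage of the disc, and distinct branches of the same order have disjoint images.

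Since $f^n$ is a covering over the annulus above, every branch of order $n\ge1$ on $B_R$ extends to $B_{R+\epsilon_n}$. If $\sup_{B_R}g^\#>\frac12e^{-\gamma n}$, then by (F4) the image of the extension has area at least $C^{-1}\epsilon_n^2e^{-2\gamma n}$. Hence at most $C_1n^6e^{2\gamma n}$ branches of order $n$ have this property, where $C_1$ depends only on $R_0$ and $d$. Choose $n_1$ with
$$C_\varrho C_1\sum_{n>n_1}n^6e^{-2\gamma n}\le\tfrac14,\qquad e^{-\gamma n_1}\le\tfrac1{100}.$$
Call a branch on $B_R$ \emph{good} if each of its tails $h$ of order $j>n_1$ satisfies $h^\#\le\frac12e^{-\gamma j}$ on $B_R$. There are finitely many branches of order at most $n_1$, and they extend past $\overline{B_R}$. So every tail $h$ of a good branch satisfies
\begin{equation}\label{shrink}
h^\#\le Ce^{-\gamma j}\ \text{ on }B_R,\qquad\text{where $j$ is the order of $h$}.
\end{equation}

Choose $r_0<R_0/2$ such that $f^j(\overline{B_{2r_0}})\cap\overline{B_{2r_0}}=\emptyset$ for $1\le j\le n_1$. We will rescale by $1/r_0$ at the end. Until then we write
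$$\hD=B_{2r_0},\qquad D=\overline{B_{r_0}},\qquad D_0=B_{r_0/4}.$$
Finally, choose $n_2$ with $f^{n_2}(D_0)\supset J$.

\begin{Lemma}\label{tail}
For all $x$ outside a set of $\mu$-measure at most $Ce^{-\kappa n}$, there is a good branch $g$ of order between $1$ and $n$ with $x\in g(D_0)$.
\end{Lemma}
\begin{proof}
Let $z_0,z_1,\dots$ be the backward chain. If $z_i\in D_0$, we may begin a \emph{trial} at time $i$. It \emph{fails at age $j$} if $j$ is the least integer for which no good branch of order $j$ sends $z_i$ to $z_{i+j}$.

Suppose this happens, and let $g$ be the good branch of order $j-1$ that sends $z_i$ to $z_{i+j-1}$. One possibility is that $g(B_R)$ contains a critical value of $f$. This holds for at most $2d$ branches of order $j-1$, and for none if $j\le n_0$. Otherwise, as $g(B_R)$ is simply connected, $g$ lifts to a branch of order $j$ sending $z_i$ to $z_{i+j}$. That branch must violate the derivative bound, and $j>n_1$. By the choice of $n_0$ and $n_1$, the conditional probability of failure at age $j$ is therefore at most a number $q_j$, where
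$$\sum_jq_j\le\tfrac12,\qquad q_j\le Ce^{-\gamma j}.$$

Begin the first trial at the first visit to $D_0$. Begin each later trial at the first visit to $D_0$ at or after the previous failure. From any state the chain is in $D_0$ after $n_2$ steps with probability at least $C^{-n_2}$. So for small $\kappa$, each waiting time $Y$ satisfies $\mathbb E(e^{\kappa Y}\mid\text{past})\le1.1$, and also $\sum_jq_je^{\kappa j}\le0.6$. Almost surely some trial never fails. Let $\sigma$ be its starting time. Summing over the number of failures and using the strong Markov property,
$$\mathbb E e^{\kappa\sigma}\le1.1\sum_{l\ge0}(0.66)^l<4.$$
Thus $\mathbb P(\sigma\ge n)\le4e^{-\kappa n}$. If $\sigma<n$, a good branch of order $n-\sigma$ sends $z_\sigma\in D_0$ to $z_n$. Starting the chain with law $\mu$, the point $z_n$ has law $\mu$.
\end{proof}

\subsubsection{Constructing the system}
Let $\mathcal G$ be the set of branches $g$ on $\hD$ with the following property: every tail $h$ of $g$ of positive order with $h(\hD)\cap\hD\ne\emptyset$ has no pole and satisfies $|h'|\le\frac1{100}$ on $\hD$. The set $\mathcal G$ is closed under taking tails. By the chain rule, if $g,h\in\mathcal G$ and $h(\hD)\subset\hD$, then $g\circ h\in\mathcal G$.

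Good branches belong to $\mathcal G$. Indeed, a tail $h$ as above has order greater than $n_1$ by the choice of $r_0$. So $h^\#\le\frac1{200}$, the image of $h$ lies in $B_1$, and $|h'|\le2h^\#$.

Let $U$ be the connected component of $\bigcup_{g\in\mathcal G}g(D_0)$ that contains $D_0$.

\begin{Lemma}\label{nice}
We have $U\subset B_{r_0/2}$. If $g,h\in\mathcal G$, the order of $g$ is at most that of $h$, and $g(U)\cap h(U)\ne\emptyset$, then $h(U)\subset g(U)$.
\end{Lemma}
\begin{proof}
Define $U_n$ as $U$, using only branches of order at most $n$. Then $U_0=D_0$ and $U=\bigcup_nU_n$. Suppose $U_j\subset B_{r_0/2}$ for $j<n$, and let $z\in U_n\setminus D_0$. Then $z$ lies in a connected set $Y=h_1(D_0)\cup\dots\cup h_l(D_0)$ that meets $D_0$, where the $h_i\in\mathcal G$ have orders in $[1,n]$. Let $h$ be one of these with least order $j$. The set $f^j(Y)$ is connected, contains $D_0$, and is a union of images of $D_0$ under tails of the $h_i$. So $f^j(Y)\subset U_{n-j}\subset\hD$, and therefore $Y\subset h(\hD)$. The set $h(\hD)$ thus meets $D_0$, so it has diameter at most $r_0/25$. Hence $|z|<r_0/2$, and the first assertion follows by induction.

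Consequently $U$ is a union of sets $h_*(D_0)$ with $h_*\in\mathcal G$ and $h_*(\hD)\subset\hD$. For $h\in\mathcal G$, the set $h(U)$ is then a connected union of sets $(h\circ h_*)(D_0)$ with $h\circ h_*\in\mathcal G$. If it meets $U$, it lies in $U$. This proves the second assertion when $g$ is the identity. If $g$ has order $n$, apply this case to the tail $f^n\circ h$. We get $f^n(h(U))\subset U$, and so $h(U)\subset g(U)$ by connectedness.
\end{proof}

Let $\mathcal R$ be the set of good branches $g$ of positive order with $g(U)\subset U$. Let $\{g_a\}_{a\in\A}$ consist of those $g\in\mathcal R$ for which $g(U)$ is not contained in $h(U)$ for any $h\in\mathcal R$ of smaller order. Let $n_a$ be the order of $g_a$. By Lemma \ref{nice} the sets $g_a(U)$ are pairwise disjoint. By the same lemma, if $x\in U$, then a branch given by Lemma \ref{tail} belongs to $\mathcal R$. Hence the sets $g_a(U)$ cover $\mu$-almost all of $U$, and
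\begin{equation}\label{exptail}
\sum_{n_a>n}\mu(g_a(U))\le Ce^{-\kappa n}.
\end{equation}

Put $X=\overline{U\cap J}$. Each $g_a(\hD)$ meets $U$ and has diameter at most $r_0/25$, so it lies in $D$. If $\K=\R$, every branch maps the infinite compact set $X\subset\R$ into $S$, and so maps $\hD\cap\R$ into $S$. Thus (S1) holds after rescaling. Part (1) holds by construction. Part (2) follows from \eqref{shrink} and the fact that $f$ is Lipschitz on the sphere.

Put $\tilde p_a=\exp(S_{n_a}\varphi\circ g_a)$ on $X$. By \eqref{shrink}, the functions $\log\tilde p_a$ are uniformly $\alpha$-H\"older. By (F1) and disjointness,
$$\tilde\mu|_U=\sum_ag_a(\tilde p_a\,\tilde\mu|_U),\qquad \|\tilde p_a\|\le C\mu(g_a(U)).$$
Let $\mathcal L_UF=\sum_a\tilde p_a\,F\circ g_a$. As in \eqref{holder}, the functions $\log\mathcal L_U^n1$ are uniformly $\alpha$-H\"older. Also, $\mathcal L_U^n1$ has average $1$ with respect to $\tilde\mu|_U$. A subsequence of the Ces\`aro averages therefore converges uniformly to an $\alpha$-H\"older function $\varrho_U>0$ with $\mathcal L_U\varrho_U=\varrho_U$. Define
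$$p_a=\tilde p_a\,\frac{\varrho_U\circ g_a}{\varrho_U},\qquad \nu=\frac{\varrho_U\,\tilde\mu|_U}{\tilde\mu(U)}.$$
Then (S2) holds. Property (S3) follows from \eqref{exptail}, the boundedness of $\varphi$, and the Lipschitz bound on $f$. The measure $\nu$ has no atoms and has support $X$. In particular $\A$ has at least two letters.

The double sum in Part (3) is a measure of finite mass $Z\ge1$. It is $f$-invariant because $\sum_ag_a(p_a\nu)=\nu=\sum_ap_a\nu$. It is absolutely continuous with respect to $\mu$ because $g_a(p_a\nu)\le\nu\le C\mu$ and $\mu$ is invariant. By ergodicity it equals $Z\mu$.

\subsubsection{Proof of (S4), (S5) and uniformity}
The following lemma uses Ritt's theorem in the manner of \cite{EvS}.
\begin{Lemma}\label{ritt}
Let $f$ be non-exceptional. Let $g_1,g_2:\hD\to D$ be branches of positive order with $|g_i'|\le\frac12$ that do not commute. Then $\cN_\infty g_1\not\equiv\cN_\infty g_2$.
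\end{Lemma}
\begin{proof}
Let $m_i$ be the order of $g_i$ and $x_i$ its fixed point. The Koenigs function $h_i=\lim_j(g_i^j-x_i)/g_i'(x_i)^j$ is univalent on $\hD$, linearizes $g_i$, and satisfies $\cN h_i=\cN_\infty g_i$. Suppose $\cN h_1\equiv\cN h_2$. Then $h_2$ is an affine function of $h_1$. So, with $\Psi=h_1^{-1}$, there are affine contractions $A_i$ such that $g_i\circ\Psi=\Psi\circ A_i$, and $A_1$ is linear. Thus $\Psi=f^{m_i}\circ\Psi\circ A_i$. The identity for $i=1$ extends $\Psi$ meromorphically to $\C$, and then both identities hold on $\C$. It follows that
$$\Psi\circ A_1^{-1}\circ A_2^{-1}=f^{m_1+m_2}\circ\Psi=\Psi\circ A_2^{-1}\circ A_1^{-1}.$$
The two affine maps here are distinct and have the same linear part. So $\Psi$ is periodic, contradicting (F3).
\end{proof}

Two distinct letters do not commute, since their images of $U$ are disjoint subsets of $U$. By Lemma \ref{ritt}, the integrand in (S4) has finitely many zeros in $D$. As $\nu$ has no atoms, (S4) holds for large $L$.

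In (S5) we may assume $G(0)=0$. These maps form a compact family, so it is enough to show that the integral never vanishes. If it does, then $\re G$ is constant on $J\cap D_0$. For $\K=\R$ this contradicts the injectivity of $G$. For $\K=\C$ it contradicts (F2), because the level sets of $\re G$ are locally smooth curves.

It remains to prove the last assertion of Theorem \ref{induce}. The polynomial $f_{c_0}$ is not exceptional, since exceptional polynomials have Julia sets in circles. Let $\mu_c$ be the measure of maximal entropy of $f_c$. Here $\varphi=-\log d$ and $\varrho=\varrho_U=1$. Choose the translation and the numbers $n_0,R_0,n_1,r_0,n_2$ for $f_{c_0}$. Since $c_0\neq0$, every compact subset of $\C$ lies in $f_{c_0}^n(D_0)$ for large $n$. So we may take $n_2$ such that $f_{c_0}^{n_2}(D_0)$ contains a closed disc containing all nearby Julia sets. The conditions defining these numbers are open in $c$, so we may run the construction with the same numbers for all $c$ near $c_0$.

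The radius $R$ depends on $c$, but the estimates involve only $R_0$. The constant in \eqref{shrink} is uniform by Cauchy's estimate, since all branches take values in a fixed bounded set. Also $\mu_c(U)\ge\mu_c(D_0)\ge d^{-n_2}$. Hence (S1)--(S3) and Parts (1)--(3) hold with a uniform $L$. Moreover $p_a=d^{-n_a}\le\frac12$, so by (S3) there are two distinct letters $a_1,a_2$ of uniformly bounded order.

Suppose that the integral in (S4) or in (S5) tends to $0$ along a sequence $c\to c_0$. We have $\nu\ge\mu_c|_{D_0}$, and $\mu_c\to\mu_{c_0}$ weakly by continuity of the Green function (see Section \ref{sec:mandel}). In the case of (S5), a limit of the normalized maps $G$ has constant real part on $J(f_{c_0})\cap D_0$, which was excluded above. In the case of (S4), pass to a subsequence along which $n_{a_i}$ is constant and $g_{a_i}$ converges to a branch $g_i$ for $f_{c_0}$. Then $\cN_\infty g_{a_i}\to\cN_\infty g_i$ uniformly on $D$. So $\cN_\infty g_1=\cN_\infty g_2$ on $J(f_{c_0})\cap D_0$, and hence on $\hD$. But $g_{a_1a_2}$ and $g_{a_2a_1}$ are distinct branches of the same order, so their images are disjoint. By Hurwitz's theorem $g_1\circ g_2\ne g_2\circ g_1$. This contradicts Lemma \ref{ritt}, and Theorem \ref{induce} is proved. \hfill$\Box$

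\subsection{Statement of the spectral gap and reduction to a cancellation lemma}
We return to an arbitrary $(L,\alpha)$-system over $\K$. A \emph{frequency} is a number $\zeta=b-i\ell$ with $b\in\R$ and $\ell\in\mathbb Z$, where $\ell=0$ if $\K=\R$. It defines a character of $\C^*$ and a transfer operator on $C(X)$:
$$\chi_\zeta(z)=|z|^{ib}(z/|z|)^\ell=e^{i\re(\zeta\log z)},\qquad P_\zeta F=\sum_{a\in\A}p_a\,\chi_\zeta(g_a')\,F\circ g_a .$$

\begin{theorem}\label{gap}
There are $C,\kappa_1>0$ such that for every frequency with $|\zeta|\ge1$, every $n\ge0$ and every $\alpha$-H\"older $F:X\to\C$,
$$\|P_\zeta^nF\|\le C|\zeta|e^{-\kappa_1n}\|F\|_\alpha .$$
\end{theorem}

Let $\eta_1\in(0,1)$ be a constant to be chosen, and put
$$r=\eta_1/|\zeta|,\qquad \dd(x,y)=(|x-y|/r)^\alpha .$$
A pair of continuous functions $F:X\to\C$ and $H:X\to(0,\infty)$ is \emph{controlled} if $|F|\le H$ and, whenever $|x-y|\le r$,
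$$|F(x)-F(y)|\le\dd(x,y)H(y),\qquad|H(x)-H(y)|\le\dd(x,y)H(y).$$
Given also an integer $N$ and $\theta\in(0,\frac12)$, define
$$F^+=P_\zeta^NF,\qquad\bar H=\big(P_0^N(H^2)\big)^{1/2},\qquad H^+=\max\{|F^+|,(1-\theta)\bar H\},$$
and let $W=\{x\in X:|F^+(x)|\le(1-\theta)\bar H(x)\}$. The passage from $H$ to $H^+$ plays the role of a Dolgopyat operator, and $W$ is the set where cancellation occurs.

\begin{Lemma}\label{dolg}
There are $\eta_1,\eta_2\in(0,1)$ such that for every sufficiently large $N$ there is $\theta=\theta(N)\in(0,\frac12)$ with the following properties, for every $|\zeta|\ge1$ and every controlled pair $(F,H)$.
\begin{enumerate}
\item The pair $(F^+,H^+)$ is controlled, and $(H^+)^2\le(1-\theta\mathbf 1_W)P_0^N(H^2)$.
\item If a word $w$ satisfies $K^{-1}e^{-L\sqrt N}\eta_2r\le s(w)\le\eta_2r$, then $g_{wv}(X)\subset W$ for some test word $v$.
\end{enumerate}
\end{Lemma}

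\begin{proof}[Proof of Theorem \ref{gap} assuming Lemma \ref{dolg}]
Assume $\|F\|_\alpha=1$. The pair $(F_0,H_0)=(F,1)$ is controlled since $r\le1$. Iterating Lemma \ref{dolg}(1) gives controlled pairs $(F_i,H_i)$ and sets $W_i$, with $F_i=P_\zeta^{iN}F$ and $H_i^2\le(1-\theta\mathbf 1_{W_i})P_0^N(H_{i-1}^2)$. Fix $x\in X$ and an integer
\begin{equation}\label{mlarge}
m\ge\log_2\frac1{\eta_2r}+k+1 .
\end{equation}
Let $\omega$ be a random word with law $\mathbb P_x^{2mN}$. Write $\omega(i,j]=\omega_{i+1}\cdots\omega_j$ and $y_i=g_{\omega(iN,2mN]}(x)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{product}
|P_\zeta^{2mN}F(x)|^2\le P_0^{mN}(H_m^2)(x)\le\mathbb E\prod_{i=1}^m\big(1-\theta\mathbf 1_{W_i}(y_i)\big).
\end{equation}
We reveal the letters of $\omega$ from left to right. For $1\le i\le m$ define the stopping time
$$\tau_i=\min\{t>iN:\ s(\omega(iN,t])\le\eta_2r\}.$$
By \eqref{mlarge}, $\tau_i+k\le2mN$. Call a letter $a$ \emph{long} if $n_a>\sqrt N$, and call $i$ \emph{regular} if $\omega_{\tau_i}$ is not long. For regular $i$, the word $\omega(iN,\tau_i]$ satisfies the hypothesis of Lemma \ref{dolg}(2), by \eqref{koebe} and (S3).

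\smallskip
\emph{Step 1: few indices share a stopping time.} If $i<j$ and $\tau_i=\tau_j=t$, then
$$\eta_2r<s(\omega(iN,t-1])\le2^{-(j-i)}s(\omega(jN,t-1])\le2^{-(j-i)}Ke^{Ln_{\omega_t}}\eta_2r .$$
So at most $C_2n_{\omega_t}$ indices have $\tau_i=t$, where $C_2$ does not depend on $N$.

\smallskip
\emph{Step 2: most indices are regular.} Let $\Sigma$ be the sum of $n_{\omega_t}$ over all $t$ for which $\omega_t$ is long. By (S3), the sum of $\|p_a\|e^{n_a/L}$ over long letters is at most $Le^{-\sqrt N/L}$. Applying Lemma \ref{basic}(1) one letter at a time gives
$$\mathbb Ee^{\Sigma/L}\le\big(1+Ce^{-\sqrt N/L}\big)^{2mN},$$
with $C$ independent of $N$. Fix $N$ so large that Lemma \ref{dolg} applies and $2CNe^{-\sqrt N/L}\le1/(4C_2L)$. Then
$$\mathbb P\big(\Sigma>m/(2C_2)\big)\le e^{-m/(4C_2L)}.$$
Suppose $\Sigma\le m/(2C_2)$. By Step 1 at least $m/2$ indices are regular. By Step 1 again, the set $\mathcal T=\{\tau_i:i\text{ regular}\}$ has at least $m/(2C_2\sqrt N)$ elements.

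\smallskip
\emph{Step 3: each element of $\mathcal T$ gives a chance of cancellation.} Let $t_1=\min\mathcal T$, and let $t_{j+1}$ be the least element of $\mathcal T$ that is at least $t_j+k$. We set these equal to $\infty$ when undefined. Whether $t\in\mathcal T$ depends only on $\omega(0,t]$, so the $t_j$ are stopping times. If $\Sigma\le m/(2C_2)$, then $t_{m'}<\infty$ for $m'=\lceil m/(2C_2k\sqrt N)\rceil$.

When $t_j<\infty$, let $i_j$ be the least index with $\tau_{i_j}=t_j$. The indices $i_j$ are distinct. Lemma \ref{dolg}(2), applied to $\omega(i_jN,t_j]$ and the set $W_{i_j}$, provides a test word $v_j$. The sets $W_i$ are not random, so $v_j$ is determined by $\omega(0,t_j]$. Let $E_j$ be the event that $t_j<\infty$ and $\omega(t_j,t_j+k]=v_j$. On $E_j$ we have $y_{i_j}\in W_{i_j}$.

On $\{t_j<\infty\}$, the events $E_1,\dots,E_{j-1}$ are determined by $\omega(0,t_j]$, and by \eqref{test} the conditional probability of $E_j$ is at least $p_0$. By induction on $j$,
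$$\mathbb E\Big(\mathbf 1_{\{t_j<\infty\}}\prod_{l\le j}(1-\theta\mathbf 1_{E_l})\Big)\le(1-\theta p_0)^j.$$
So \eqref{product} is at most $e^{-m/(4C_2L)}+(1-\theta p_0)^{m'}$.

\smallskip
The operator $P_\zeta$ does not increase the supremum norm. Hence there is $C_3$ such that $\|P_\zeta^nF\|\le Ce^{-\kappa n}$ for all $n\ge C_3(1+\log|\zeta|)$. For smaller $n$, the theorem follows from $\|P_\zeta^nF\|\le1$ as soon as $\kappa_1\le1/C_3$.
\end{proof}

\subsection{Proof of Lemma \ref{dolg}}
Put $\eta=2^{-\alpha N}$, and assume $N\ge N_0$ and $\eta\le\frac1{10}$. For $u\in\A^N$ we have $\dd(g_ux,g_uy)\le\eta\,\dd(x,y)$.

\subsubsection{Proof of Part (1)}
Let $x,y\in X$ with $|x-y|\le r$, and write $\dd=\dd(x,y)\le1$. Put $\pi_u=p_u\chi_\zeta(g_u')$. By \eqref{koebe} and \eqref{holder}, each of the ratios $\pi_u(x)/\pi_u(y)$ and $p_u(x)/p_u(y)$ is the exponential of a number of modulus at most
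$$C|x-y|^\alpha+K|\zeta||x-y|\le(C+K)\eta_1^\alpha\,\dd .$$
Fix $\eta_1$, independently of $N$, so that both ratios are within $\dd/10$ of $1$. Since $|F(g_ux)|\le1.1H(g_uy)$,
\begin{align*}
|F^+(x)-F^+(y)|&\le\sum_{u\in\A^N}\Big(|\pi_u(x)-\pi_u(y)|\,|F(g_ux)|+p_u(y)|F(g_ux)-F(g_uy)|\Big)\\
&\le0.21\,\dd\,P_0^NH(y)\le\tfrac14\dd\,\bar H(y).
\end{align*}
Similarly, $\bar H(x)/\bar H(y)$ lies between $(1-\dd/10)^{3/2}$ and $(1+\dd/10)^{3/2}$, so $|\bar H(x)-\bar H(y)|\le\frac14\dd\,\bar H(y)$. The same bound follows for $|H^+(x)-H^+(y)|$. As $H^+\ge\frac12\bar H$, the pair $(F^+,H^+)$ is controlled. Finally $|F^+|\le\bar H$ by Cauchy--Schwarz. So $H^+\le\bar H$ everywhere, and $H^+=(1-\theta)\bar H$ on $W$.

\subsubsection{Proof of Part (2)}
Let $u_1,u_2$ be as in Claim \ref{uni}. Let $h$ be a branch of $\log(g_{u_1}'/g_{u_2}')$ on $\hD$. On $D$ we have $\delta_1\le|h'|\le2K$ and $|h''|\le2K$. Fix $\eta_2$ with $8K\eta_2\le\min\{1,\delta_1\delta_2\}$. Put $\theta=\frac12\eta^2e^{-CN}$, where $e^{-CN}$ is the lower bound for $p_{u_1},p_{u_2}$ in Claim \ref{uni}.

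Write $s=s(w)$ and $z_0=g_w(0)$. Let $v,v'$ be the test words given by Claim \ref{ncp} for $w$ and
$$\be=\frac{\zeta h'(z_0)}{|\zeta h'(z_0)|}.$$
Note that $\be$ is real if $\K=\R$. Suppose that there are $x\in g_{wv}(X)\setminus W$ and $y\in g_{wv'}(X)\setminus W$. Then $|x-y|\le2s\le r$. We obtain a contradiction by estimating
$$\Theta=\re\big(\zeta(h(x)-h(y))\big)$$
in two ways.

First, $|h(x)-h(y)-h'(z_0)(x-y)|\le4Ks^2$. Since $|\zeta|s\le\eta_2$, this gives
$$\tfrac12\delta_1\delta_2|\zeta|s\le|\Theta|\le4K|\zeta|s\le1 .$$
By the lower bound on $s$,
\begin{equation}\label{lower}
|e^{i\Theta}-1|\ge\frac{|\Theta|}2\ge\frac{\delta_1\delta_2\eta_1\eta_2}{4K}\,e^{-L\sqrt N}.
\end{equation}

Second, put $Y_u=\chi_\zeta(g_u')\,F\circ g_u$, so that $F^+=\sum_{u\in\A^N}p_uY_u$. Then
$$\bar H^2-|F^+|^2=\sum_{u\in\A^N}p_u|Y_u-F^+|^2+\sum_{u\in\A^N}p_u\big(H^2\circ g_u-|Y_u|^2\big),$$
and all terms on the right are non-negative. Outside $W$ the left side is at most $2\theta\bar H^2$. So at both $x$ and $y$, for $u\in\{u_1,u_2\}$,
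$$|Y_u-F^+|\le\eta\bar H,\qquad H^2\circ g_u\le|Y_u|^2+\eta^2\bar H^2.$$
At these points $|Y_u|\ge(1-\theta-\eta)\bar H\ge0.8\bar H$. Therefore $|Y_{u_1}/Y_{u_2}-1|\le3\eta$ and $H\circ g_u\le2|F\circ g_u|$ there. Since $(F,H)$ is controlled, the last inequality gives $|F(g_ux)/F(g_uy)-1|\le2\eta$. Now
$$e^{i\Theta}=\frac{Y_{u_1}(x)}{Y_{u_2}(x)}\cdot\frac{Y_{u_2}(y)}{Y_{u_1}(y)}\cdot\frac{F(g_{u_1}y)}{F(g_{u_1}x)}\cdot\frac{F(g_{u_2}x)}{F(g_{u_2}y)} .$$
Hence $|e^{i\Theta}-1|\le C2^{-\alpha N}$ with an absolute constant $C$. For large $N$ this contradicts \eqref{lower}. So one of $g_{wv}(X)$ and $g_{wv'}(X)$ lies in $W$. \hfill$\Box$

\section{The derivative cocycle at exponentially small scales}
The spectral gap implies that the law of $g_u'(y)$, for a random word $u\in\A^n$, is bounded by a multiple of Haar measure on $\K^*$, down to scales exponentially small in $n$. This takes the place of the equidistribution theorem of \cite{ARW2}. We allow an extra factor $V$, which will be the gradient of a phase. Let $\mathfrak d=\dim_\R\K\in\{1,2\}$.

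\begin{theorem}\label{equi}
Fix an $(L,\alpha)$-system over $\K$. Let $M\ge1$, and let $V:X\to\K$ be $M$-Lipschitz. Let $y\in X$, $z_0\in\K^*$ and $0<\rho\le\frac12$, and assume that $M^2\rho^{-4}\le e^{\kappa_1n}$. Then
$$\mathbb P_y^n\Big(u:\ |V(g_uy)|\ge\frac1M,\ \ |V(g_uy)g_u'(y)-z_0|\le\rho|z_0|\Big)\le C\rho^{\mathfrak d}.$$
\end{theorem}
\begin{proof}
Let $\vartheta:[0,\infty)\to[0,1]$ be $2$-Lipschitz, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Consider the measure
$$\sigma=\sum_{u\in\A^n}p_u(y)\,\vartheta(M|V(g_uy)|)\,\delta_{V(g_uy)g_u'(y)}$$
on $\K^*$. We have $\int\chi_\zeta\,d\sigma=P_\zeta^nF_\zeta(y)$, where $F_\zeta=\vartheta(M|V|)\chi_\zeta(V)$. The function $z\mapsto\vartheta(|z|)\chi_\zeta(z)$ is $C(1+|\zeta|)$-Lipschitz on $\C$, so $\|F_\zeta\|_\alpha\le CM^2(1+|\zeta|)$.

If $|z-z_0|\le\rho|z_0|$, then $|\log(z/z_0)|\le2\rho$. Majorize the indicator of this set by a product of Fej\'er kernels in $\log|z|$ and $\arg z$, using only the first factor if $\K=\R$. The probability in question is then at most
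$$C\rho^{\mathfrak d}\sum_{|\ell|\le1/\rho}\int_{|b|\le1/\rho}\Big|\int\chi_{b-i\ell}\,d\sigma\Big|\,db,$$
where only $\ell=0$ appears if $\K=\R$. For $|\zeta|<1$ bound the integrand by $1$, and for $|\zeta|\ge1$ use Theorem \ref{gap}. We obtain $C\rho^{\mathfrak d}(1+M^2\rho^{-4}e^{-\kappa_1n})$.
\end{proof}

\section{Proof of Theorem \ref{main}}
We first bound oscillatory integrals for a system, with polynomial dependence on the phase and the amplitude.

\begin{Proposition}\label{osc}
Fix an $(L,\alpha)$-system over $\K$. Let $M\ge1$. Let $\Phi:D\cap\K\to\R$ have a gradient that is bounded by $M$ and $M$-Lipschitz. Let $\psi:X\to\C$ satisfy $\|\psi\|_\alpha\le M$, and assume that $|\nabla\Phi|\ge1/M$ wherever $\psi\ne0$. Then for all $t\ge1$,
$$\Big|\int e^{it\Phi}\psi\,d\nu\Big|\le CM^Ct^{-\kappa}.$$
\end{Proposition}
\begin{proof}
Put $T=t^\epsilon$, where $\epsilon\le\frac16$ is chosen below. The integral is at most $M$, so we may assume that $t$ is large and $M\le T^{1/10}$.

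\smallskip
\emph{Decomposition.} For a word $w$, let $w^-$ be $w$ without its last letter. Put
$$\mathcal U=\{u:\ s(u)\le T^3/t<s(u^-)\},\qquad\mathcal V=\{v:\ s(v)\le T^{-2}<s(v^-)\}.$$
These words have length at most $C\log t$. Iterating (S2) and using \eqref{holder},
$$\nu=\sum_{u\in\mathcal U}\sum_{v\in\mathcal V}g_{uv}(p_{uv}\nu),\qquad\sum_{u\in\mathcal U}\|p_u\|\le C,\qquad\sum_{v\in\mathcal V}\|p_v\|\le C.$$
We discard two kinds of words. First, since $T^3/t\le t^{-1/2}$, Lemma \ref{basic}(2) gives $\kappa_2>0$, independent of $\epsilon$, such that the words $u\in\mathcal U$ of length less than $\kappa_2\log t$ have total weight at most $Ct^{-\kappa}$. We now fix $\epsilon$ with $13\epsilon\le\kappa_1\kappa_2$. Second, consider the words of $\mathcal U$ or $\mathcal V$ whose last letter $a$ has $e^{Ln_a}>T^{1/4}$. By (S3), and since $\sum_{w\in\A^j}\|p_w\|\le C$ for every $j$, their total weight is at most $CT^{-\kappa}\log t$. The remaining pairs satisfy
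\begin{equation}\label{window}
K^{-2}T^{1/2}\le t\,s(u)s(v)\le T .
\end{equation}

\smallskip
\emph{Linearization.} Let $V$ be the complex conjugate of $\nabla\Phi\in\K$. For each $v$ choose $y_v\in g_v(X)$, and put
$$G_v=\frac{g_v-y_v}{s(v)},\qquad Z_{u,v}=t\,s(v)\,V(g_uy_v)\,g_u'(y_v).$$
By \eqref{koebe}, the gradient of $\Phi\circ g_u$ is $CMs(u)$-Lipschitz. Since $t\,s(u)s(v)^2\le1/T$, for $x\in X$ we have
$$t\Phi(g_{uv}x)=t\Phi(g_uy_v)+\re(Z_{u,v}G_v(x))+O(M/T).$$
Also $\psi(g_{uv}x)p_u(g_vx)=p_u(y_v)\big(\psi(g_uy_v)+O(MT^{-2\alpha})\big)$. For $Z\in\K$ put
$$I_v(Z)=\int e^{i\re(ZG_v(x))}p_v(x)\,d\nu(x).$$
We conclude that
\begin{equation}\label{linear}
\Big|\int e^{it\Phi}\psi\,d\nu\Big|\le M\sum_v\sum_up_u(y_v)\,|I_v(Z_{u,v})|+CM^2T^{-\kappa},
\end{equation}
where the sum is over the remaining pairs with $|V(g_uy_v)|\ge1/M$. By \eqref{window}, these pairs have $T^{1/3}\le|Z_{u,v}|\le T^2$.

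\smallskip
\emph{Equidistribution.} Fix $v$, a length $n\ge\kappa_2\log t$, and $R\in[T^{1/3},T^2]$. Consider the words $u$ of length $n$ in \eqref{linear} with $R\le|Z_{u,v}|<2R$. Cover this shell by the cells of a grid in $\K$ of mesh $1/T$. Theorem \ref{equi} applies with $\rho=2/(TR)$, because $M^2\rho^{-4}\le T^{13}\le e^{\kappa_1n}$. It shows that the words for which $Z_{u,v}$ lies in a given cell have weight at most $C(TR)^{-\mathfrak d}$. Since $|G_v|\le2$, the function $I_v$ is $2\|p_v\|$-Lipschitz. So the sum of $p_u(y_v)|I_v(Z_{u,v})|$ over the words under consideration is at most
\begin{equation}\label{average}
CR^{-\mathfrak d}\int_{|Z|\le3R}|I_v(Z)|\,dZ+C\|p_v\|/T .
\end{equation}

\smallskip
\emph{The averaged Fourier transform.} This step corresponds to the use of Hochman's lemma \cite{Ho} in \cite{ARW2}. By \eqref{koebe}, $|G_v(x)-G_v(x')|\ge|x-x'|/K$. Majorizing the indicator of $\{|Z|\le3R\}$ by $Ce^{-|Z|^2/(2R^2)}$ and expanding the square gives
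$$R^{-\mathfrak d}\int_{|Z|\le3R}|I_v(Z)|^2\,dZ\le C\|p_v\|^2\iint e^{-R^2|x-x'|^2/(2K^2)}\,d\nu(x)d\nu(x')\le C\|p_v\|^2R^{-\kappa}.$$
For the last inequality, split the integral at $|x-x'|=R^{-1/2}$ and use Lemma \ref{frostman}. By Cauchy--Schwarz, \eqref{average} is at most $C\|p_v\|T^{-\kappa}$. Sum this over $v$, over the $O(\log t)$ lengths $n$, and over $O(\log t)$ dyadic shells. Then \eqref{linear} gives the proposition.
\end{proof}

\begin{Proposition}\label{sphere}
Let $f,\mu$ be as in Theorem \ref{induce}. There are $C,\kappa>0$ with the following properties.
\begin{enumerate}
\item Every spherical disc of radius $\rho$ has $\mu$-measure at most $C\rho^\kappa$.
\item Let $M\ge1$. Let $\Phi:S\to\R$ and $\psi:S\to\C$ satisfy $\|\Phi\|_{C^2},\|\psi\|_{C^1}\le M$. Assume that the gradient of $\Phi$ along $S$ has norm at least $1/M$ wherever $\psi\ne0$. Then for all $t\ge1$,
$$\Big|\int e^{it\Phi}\psi\,d\mu\Big|\le CM^Ct^{-\kappa}.$$
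\end{enumerate}
The constants are uniform for the measures $\mu_c$ as $c$ ranges over a compact set of parameters whose Julia sets lie in no circle.
\end{Proposition}
\begin{proof}
A M\"obius conjugation changes only the constants, so we may use Theorem \ref{induce}(3). The preimage under $g_{a,j}$ of a disc of radius $\rho$ lies in the image of that disc under $f^{n_a-j}$. So it has diameter at most $e^{Cn_a}\rho$. By Lemma \ref{frostman}, the measure in (1) is at most
$$\sum_an_a\|p_a\|\min\{1,\,Ce^{Cn_a}\rho^\kappa\}.$$
The maps $g_{a,j}$ have uniformly bounded spherical derivative on $\hD$. Being holomorphic, they are therefore uniformly $C^2$ as maps from $D$ to the sphere. By Theorem \ref{induce}(2), the phase $\Phi\circ g_{a,j}$ and the amplitude $(\psi\circ g_{a,j})\,p_a/\|p_a\|$ satisfy the hypotheses of Proposition \ref{osc}, with $CMe^{Ln_a}$ in place of $M$. So the integral in (2) is at most
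$$CM^C\sum_an_a\|p_a\|\min\{1,\,e^{Cn_a}t^{-\kappa}\}.$$
In both sums use $\min\{1,y\}\le y^\epsilon$ with a small $\epsilon$, and then (S3). Uniformity follows from the last assertion of Theorem \ref{induce} and compactness.
\end{proof}

\noindent\textbf{Conclusion of the proof of Theorem \ref{main}.}
Write $\xi=t\be$ with $|\be|=1$ and $t$ large. If $S$ is a line, assume that $\be$ is parallel to it. Let $E=\{\infty\}$ if $S$ is the sphere or a line. If $S$ is a bounded circle, let $E$ consist of the two points where $\be$ is normal to $S$.

Suppose first that $f$ is not exceptional. For small $\rho>0$ choose $\psi:S\to[0,1]$ with $\|\psi\|_{C^1}\le C/\rho$, equal to $0$ on the $\rho$-neighbourhood of $E$ and to $1$ outside the $2\rho$-neighbourhood. Let $\Phi$ be $2\pi\langle\be,z\rangle$, cut off inside the $\rho/2$-neighbourhood of $E$. The hypotheses of Proposition \ref{sphere}(2) hold with $M=C\rho^{-C}$, uniformly in $\be$. Hence
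\begin{equation}\label{final}
|\widehat\mu(\xi)|\le C\rho^{\kappa}+C\rho^{-C}t^{-\kappa}.
\end{equation}
Taking $\rho$ to be a small negative power of $t$ gives the result.

Now suppose that $f$ is exceptional and $\mu$ is its measure of maximal entropy. Up to a M\"obius map, $\mu$ is normalized arc length on the unit circle, or its image under $z+1/z$, or the image of Haar measure on a complex torus under a holomorphic map to $\hC$ \cite{Mi}. Add to $E$ the finitely many critical values of this parametrization. From the local form $z\mapsto z^m$ at a critical point, discs of radius $\rho$ have measure at most $C\rho^\kappa$. For the same reason, $\mu$ has a smooth density $\mathsf w$ on $S\setminus E$, with $C^1$ norm at most $C\rho^{-C}$ outside the $\rho/2$-neighbourhood of $E$. With $\psi$ and $\Phi$ as above, integration by parts gives
$$\int_Se^{it\Phi}\psi\,\mathsf w=\frac it\int_Se^{it\Phi}\operatorname{div}\Big(\frac{\psi\,\mathsf w\,\nabla\Phi}{|\nabla\Phi|^2}\Big)=O(\rho^{-C}/t).$$
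So \eqref{final} holds in this case too. \hfill$\Box$

\section{Proof of Theorem \ref{mandel}}\label{sec:mandel}
We recall some standard facts; see \cite{Br,CG,DS}. The Green function
$$G(c,z)=\lim_{n\to\infty}d^{-n}\log^+|f_c^n(z)|$$
is locally H\"older continuous on $\C^2$. Let $\beta\in(0,1]$ be a H\"older exponent on $B_4\times B_4$. In the sense of distributions,
$$\mu_c=\frac1{2\pi}\Delta_zG(c,z),\qquad\bm_d=\frac1{2\pi}\Delta_c\big(G(c,c)\big).$$
The polynomial $Q_n(c)=f_c^n(c)$ has degree $d^n$, and
\begin{equation}\label{green}
G(c,c)=d^{-n}G(c,Q_n(c)).
\end{equation}
We have $|Q_n|\le2$ on $\cM_d$, and $Q_n^{-1}(B_3)\subset B_3$.

\begin{Claim}\label{circle}
If $c\in\partial\cM_d$ and $(d,c)\ne(2,-2)$, then the Julia set $J$ of $f_c$ lies in no circle.
\end{Claim}
\begin{proof}
Such a circle would be unique, and hence invariant under rotation by $2\pi/d$. If it is centred at $0$, then $J=f_c(J)$ also lies in a circle centred at $c$. So $c=0$, which is interior to $\cM_d$. Otherwise $d=2$ and the circle is a line through $0$. As $J$ is connected, it is then a segment with endpoints $\pm b\neq0$. Its image has endpoints $c$ and $c+b^2$. Thus $c=\pm b$ and $c+c^2=-c$, so $c=-2$.
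\end{proof}

For $0<\rho<\frac1{10}$, let $E_{n,\rho}$ be the set of $c\in\partial\cM_d$ for which $Q_n$ has no holomorphic inverse on $B_\rho(Q_n(c))$ sending $Q_n(c)$ to $c$. The next lemma is in the spirit of Dujardin's estimates for intersections of laminar currents \cite{Duj}.

\begin{Lemma}\label{badpar}
If $d^{-n}\le\rho^2$, then $\bm_d(E_{n,\rho})\le C\rho^\beta$.
\end{Lemma}
\begin{proof}
Let $\{z_i\}$ be a maximal $\rho$-separated subset of $\overline{B_2}$. Consider the pairs $(i,\Omega)$ where $\Omega$ is a component of $Q_n^{-1}(B_{3\rho}(z_i))$ on which $Q_n$ has degree $\deg\Omega\ge2$. The set $E_{n,\rho}$ is covered by the sets $\Omega\cap Q_n^{-1}(B_\rho(z_i))$. By the Riemann--Hurwitz formula, $\Omega$ contains at least $\frac12\deg\Omega$ critical points of $Q_n$, counted with multiplicity. The discs $B_{3\rho}(z_i)$ have bounded overlap, so
$$\sum_{(i,\Omega)}\deg\Omega\le Cd^n,\qquad\sum_{(i,\Omega)}\operatorname{Area}(\Omega)\le C.$$
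Let $\vartheta_i\ge0$ be smooth, equal to $1$ on $B_\rho(z_i)$, supported in $B_{2\rho}(z_i)$, and such that $|\Delta\vartheta_i|\le C\rho^{-2}$. Let $G_\rho$ be a mollification of $G$ at scale $\rho$. On $B_3\times B_3$ we have $|G-G_\rho|\le C\rho^\beta$, and the second derivatives of $G_\rho$ are at most $C\rho^{\beta-2}$. Since $Q_n$ is holomorphic, on $\Omega$ we have
$$|\Delta(\vartheta_i\circ Q_n)|\le C\rho^{-2}|Q_n'|^2,\qquad\big|\Delta\big(G_\rho(c,Q_n(c))\big)\big|\le C\rho^{\beta-2}(1+|Q_n'|^2).$$
The restriction of $\vartheta_i\circ Q_n$ to $\Omega$ has compact support, and $\int_\Omega|Q_n'|^2=9\pi\rho^2\deg\Omega$. By \eqref{green},
\begin{align*}
2\pi d^n\int_\Omega\vartheta_i\circ Q_n\,d\bm_d&=\int_\Omega(G-G_\rho)(c,Q_n(c))\,\Delta(\vartheta_i\circ Q_n)+\int_\Omega(\vartheta_i\circ Q_n)\,\Delta\big(G_\rho(c,Q_n(c))\big)\\
&\le C\rho^\beta\deg\Omega+C\rho^{\beta-2}\operatorname{Area}(\Omega).
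\end{align*}
Summing over the pairs gives $\bm_d(E_{n,\rho})\le C\rho^\beta+Cd^{-n}\rho^{\beta-2}$.
\end{proof}

Fix a smooth function $\psi$. We take $\psi=1$ if $d\ge3$, and assume that $\psi$ vanishes near $-2$ if $d=2$. By Claim \ref{circle}, Proposition \ref{sphere} holds with uniform constants for all $\mu_c$ with $c\in\partial\cM_d\cap\supp\psi$. Let $t=|\xi|$ be large, and put
$$T=t^{\beta/4},\qquad\rho=T^{-\eta},$$
where $\eta\in(0,\frac12)$ is a small constant to be chosen.

\medskip
\noindent\textbf{Regular parameters.}
For $c\in\partial\cM_d$ let $n(c)\le\infty$ be the least $n$ with $|Q_n'(c)|\ge t/T$. We have $Q_0'=1$ and $Q_{n+1}'=dQ_n^{d-1}Q_n'+1$. So there are constants $\kappa_3,C_4$, depending only on $d$, such that
$$n(c)\ge n_-:=\kappa_3\log t,\qquad\text{and}\qquad t/T\le|Q_{n(c)}'(c)|\le C_4t/T\quad\text{if }n(c)<\infty.$$
Take $\eta$ so small that $d^{-n_-}\le\rho^2$, and put $n_+=\lceil3\log_dt\rceil$. We may assume $n_-\le n_+$. Call $c$ \emph{regular} if $n(c)\le n_+$ and $c\notin E_{n,\rho}$ for all $n\in[n_-,n_+]$.

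Suppose that $c\notin E_{n_+,\rho}$ and $n(c)>n_+$. By Koebe's one-quarter theorem, $Q_{n_+}$ maps the disc of radius $\rho T/(4t)\ge1/t$ about $c$ into $B_3$. By \eqref{green}, the potential of $\bm_d$ lies between $0$ and $Cd^{-n_+}$ on this disc. Testing against a bump function gives $\bm_d(B_{1/(2t)}(c))\le Ct^{-3}$. All such parameters are covered by $O(t^2)$ of these discs. Together with Lemma \ref{badpar}, this shows that
\begin{equation}\label{irregular}
\bm_d(\{c\text{ is not regular}\})\le C\rho^\beta\log t+C/t .
\end{equation}

\medskip
\noindent\textbf{Passing to the dynamical plane.}
Put $r=\rho T/(32C_4t)$. Take a smooth partition of unity $\{\vartheta_j\}$ on $\C$, made of translates of one bump function along a grid of mesh comparable to $r$. We require supports of diameter at most $r$, and $l$-th derivatives of size $O(r^{-l})$ for $l\le2$. The indices $j$ for which $\supp(\vartheta_j\psi)$ contains no regular parameter contribute to $\widehat{\psi\bm_d}(\xi)$ at most a constant times \eqref{irregular}.

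For every other $j$ choose a regular $c_j\in\supp(\vartheta_j\psi)$. Put $m_j=n(c_j)$ and $z_j=Q_{m_j}(c_j)$. Let $h_j$ be the inverse of $Q_{m_j}$ on $B_\rho(z_j)$ with $h_j(z_j)=c_j$. By Koebe's theorems, $h_j(B_{\rho/4}(z_j))\supset B_{2r}(c_j)$, and on $B_{\rho/2}(z_j)$
$$C^{-1}T/t\le|h_j'|\le CT/t,\qquad|h_j''|\le CT/(\rho t).$$
Define
$$\psi_j=(\vartheta_j\psi)\circ h_j,\qquad\Phi_j=\frac{2\pi}T\langle\xi,h_j-c_j\rangle .$$
The function $\psi_j$ is supported in $B_{\rho/4}(z_j)$, and we extend it by zero. We extend $\Phi_j$ from $B_{\rho/4}(z_j)$ using a cutoff supported in $B_{\rho/2}(z_j)$. Both functions have $C^2$ norm at most $C\rho^{-2}$. On $B_{\rho/4}(z_j)$ the function $\Phi_j$ is harmonic, $C^{-1}\le|\nabla\Phi_j|\le C$, and $|\nabla\psi_j|\le C/\rho$. In particular $|\Delta(\psi_je^{iT\Phi_j})|\le CT^2$.

By \eqref{green} and the conformal change of variable $c=h_j(z)$,
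$$\Big|\int e^{2\pi i\langle\xi,c\rangle}\vartheta_j\psi\,d\bm_d\Big|=\frac{d^{-m_j}}{2\pi}\Big|\int G(h_j(z),z)\,\Delta\big(\psi_je^{iT\Phi_j}\big)(z)\,d\!\operatorname{Area}(z)\Big|.$$
On the support of $\psi_j$ we have $|h_j-c_j|\le CT/t$. So replacing $G(h_j(z),z)$ by $G(c_j,z)$ changes the last integral by at most $C(T/t)^\beta T^2\le C/T$. After this replacement the integral equals $2\pi\int e^{iT\Phi_j}\psi_j\,d\mu_{c_j}$. By Proposition \ref{sphere}(2),
\begin{equation}\label{piece}
\Big|\int e^{2\pi i\langle\xi,c\rangle}\vartheta_j\psi\,d\bm_d\Big|\le Cd^{-m_j}\rho^{-C}T^{-\kappa},
\end{equation}
where $C$ and $\kappa$ do not depend on $\eta$.

\medskip
\noindent\textbf{Conclusion of the proof.}
Fix $n\le n_+$. The discs $B_r(c_j)$ with $m_j=n$ have bounded overlap and lie in $Q_n^{-1}(B_3)$. The integral of $|Q_n'|^2$ over each of them is at least $C^{-1}\rho^2$, while its integral over $Q_n^{-1}(B_3)$ is $9\pi d^n$. So there are at most $Cd^n\rho^{-2}$ such discs, and therefore $\sum_jd^{-m_j}\le C\rho^{-2}\log t$. By \eqref{irregular} and \eqref{piece},
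$$|\widehat{\psi\bm_d}(\xi)|\le C\big(\rho^\beta+\rho^{-C}T^{-\kappa}\big)\log t+C/t .$$
For small $\eta$ this is bounded by a negative power of $t$.

Finally, $\bm_2$ has no atoms, since its potential is continuous. So $\bm_2$ is a limit in total variation of measures $\psi\bm_2$ as above, and it is Rajchman. Normalizing $\psi\bm_2$ for a suitable $\psi\ge0$ gives a probability measure on $\partial\cM_2$ with polynomial Fourier decay. \hfill$\Box$

\end{document}
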